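\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Prb}[1]{\mathbb{P}\left(#1\right)}
\newcommand{\Exb}[1]{\mathbb{E}\left[#1\right]}
\newcommand{\convd}{\xrightarrow{\ \mathrm{d}\ }}
\newcommand{\convp}{\xrightarrow{\ \mathrm{p}\ }}
\newcommand{\BS}{(\mathbf{M},d_{\mathbf{M}},\mu_{\mathbf{M}})}
\newcommand{\mG}{\mathsf{G}}
\newcommand{\mH}{\mathsf{H}}
\newcommand{\mK}{\mathsf{K}}
\newcommand{\mM}{\mathsf{M}}
\newcommand{\mP}{\mathsf{P}}
\newcommand{\mT}{\mathsf{T}}
\newcommand{\mV}{\mathsf{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ve}{\mathrm{v}}
\newcommand{\ed}{\mathrm{e}}
\newcommand{\fa}{\mathrm{f}}
\newcommand{\dep}{\operatorname{dep}}

\newtheorem{theorem}{Theorem}[section]
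\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Scaling limits of random polyhedra and random planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that random $3$-connected planar maps with $n$ edges and an arbitrary weight per vertex converge to the Brownian sphere in the Gromov--Hausdorff--Prokhorov sense, both for the graph distance and for first-passage percolation. As a consequence, Stufler's scaling limit of non-separable maps extends to all vertex weights. As our main application, we prove that the uniform random labelled planar graph with $n$ vertices converges to the Brownian sphere, whether it is required to be connected, $2$-connected or $3$-connected.
\end{abstract}

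\maketitle

\section{Introduction and main results}

\subsection{Three-connected planar maps}

Le Gall~\cite{LG} and Miermont~\cite{Mi} identified the Brownian sphere $\BS$ as the scaling limit of random quadrangulations. The same limit has since been obtained for many other random maps, see for instance~\cite{BJM,AA17,AA21}. Connectivity constraints are an obstacle, because they are hard to read off the trees that encode distances. Stufler~\cite[Thm.~1.1]{St26} recently overcame this obstacle for uniform non-separable maps, and pointed out that the $3$-connected case remained open.

Our first main result settles that case. For $x>0$, let $\mK_n^x$ be a rooted $3$-connected planar map with $n$ edges, drawn with probability proportional to $x^{\ve(\cdot)}$, where $\ve$ counts vertices. For a connected graph $G$ we write $d_G$ for the graph distance, $\mu_G$ for the stationary distribution, and $\nu_G$ for the uniform distribution on the vertices. We call a random variable $\iota$ \emph{admissible} if $\iota\ge1$ and $\Exb{e^{t\iota}}<\infty$ for some $t>0$. Giving the edges of $G$ independent copies of $\iota$ as lengths defines the first-passage percolation distance $d_G^\iota$.

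\begin{theorem}\label{te:main1}
For every $x>0$ there is a constant $c_x>0$ such that
\[
\left(\mK_n^x,\ c_x n^{-1/4}d_{\mK_n^x},\ \mu_{\mK_n^x}\right)\convd\BS
\]
in the Gromov--Hausdorff--Prokhorov sense. The Prokhorov distance between $\mu_{\mK_n^x}$ and $\nu_{\mK_n^x}$ in this space tends to zero in probability. Moreover, for every admissible $\iota$ there is a constant $c_{x,\iota}>0$ with
\[
n^{-1/4}\max_{u,v}\left|d^\iota_{\mK_n^x}(u,v)-c_{x,\iota}\,d_{\mK_n^x}(u,v)\right|\convp0 .
\]
\end{theorem}

The graphs of convex polyhedra are the $3$-connected planar graphs, and almost all of them are asymmetric~\cite{RW}. So the case $x=1$ also describes the uniform combinatorial type of convex polyhedron with $n$ edges.

Theorem~\ref{te:main1} may be passed on to less connected models. Let $\mV_n^x$ be the rooted non-separable map with $n$ edges and weight $x$ per vertex.

\begin{corollary}\label{co:nonsep}
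For every $x>0$ there is a constant $c'_x>0$ such that
\[
\left(\mV_n^x,\ c'_xn^{-1/4}d_{\mV_n^x},\ \mu_{\mV_n^x}\right)\convd\BS .
\]
\end{corollary}

The case $x=1$ is~\cite[Thm.~1.1]{St26}, where the value $c_1'=(3/8)^{1/4}$ is also determined. Our constants come from a subadditivity argument and are not explicit.

The proof of Theorem~\ref{te:main1} starts from an unconstrained Boltzmann map, whose scaling limit is due to Addario-Berry and Albenque~\cite{AA21}, and passes to its largest $3$-connected component. There are two difficulties.

The first is that this core is not isometrically embedded: it inherits a first-passage percolation distance. We compare all such distances with the distance in the quadrangulation associated with the ambient map. The plan is that of Curien and Le Gall~\cite{CLG} for triangulations, which Leh\'ericy~\cite{Le} carried out for uniform quadrangulations and uniform maps. One obtains a point-to-line time constant in a half-plane model and then cuts the finite map into thin layers. Those works use skeleton decompositions with explicit laws. We read the layers off a two-type labelled tree instead, and we recognise the core inside a layer by a local rule involving cycles of length at most four.

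The second difficulty is that the core has a random size. Stufler~\cite[Sec.~6]{St26} showed that Wiener's approximation theorem transfers convergence between different smooth mixtures of sizes, and we use his argument. To reach a fixed size, he needs a further core inside the target model. We replace this requirement by a grafting argument: up to a small error in total variation, $\mK_n^x$ consists of a map of the \emph{same} class, of smoothly distributed size, with a small map attached by three edges.

A closely related result is due to Fleurat~\cite{Fl}, who used a growth procedure to prove convergence of uniform irreducible quadrangulations. These correspond to $3$-connected maps, but his theorem concerns the distance in the quadrangulation.

\subsection{Random planar graphs}

For $k\in\{1,2,3\}$, let $\mP_n^{(k)}$ be uniform among the $k$-connected simple planar graphs on the vertex set $\{1,\dots,n\}$. These graphs do not come with an embedding. They were counted asymptotically in~\cite{BW,BGW,GN}. Chapuy, Fusy, Gim\'enez and Noy~\cite{CFGN} proved that $\mP_n^{(1)}$ has diameter $n^{1/4+o(1)}$, and left open the existence of limit laws at the scale $n^{1/4}$. Stufler~\cite{St23} found the local limit. For \emph{cubic} planar graphs, whose cores are dual to triangulations, convergence to the Brownian sphere was proved by Albenque, Fusy and Leh\'ericy~\cite{AFL} and by Stufler~\cite{St24}. Our second main result treats planar graphs without degree constraints.

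\begin{theorem}\label{te:main2}
For each $k\in\{1,2,3\}$ there is a constant $c^{(k)}>0$ such that
\[
\left(\mP_n^{(k)},\ c^{(k)}n^{-1/4}d_{\mP_n^{(k)}},\ \nu_{\mP_n^{(k)}}\right)\convd\BS
\]
in the Gromov--Hausdorff--Prokhorov sense.
\end{theorem}

In particular, the diameter, and the radius and distance profile seen from a uniform vertex, have limit laws at the scale $n^{1/4}$. The case $k=1$ also covers the largest component of the uniform planar graph, which misses only $O_p(1)$ vertices~\cite{GN}. Both the vertex weights and the random edge lengths in Theorem~\ref{te:main1} are needed for this application.

\subsection*{Notation}
We write $\ve(M)$, $\ed(M)$, $\fa(M)$ for the numbers of vertices, edges and faces of a map, and $\Delta(M)$ for the largest degree of a vertex or face. The weight $x$ is fixed, and we abbreviate $\mK_n=\mK_n^x$. The letters $c,C$ denote positive constants that may change from line to line. An event holds with high probability (w.h.p.) if its probability tends to one. The symbols $o_p$ and $O_p$ refer to orders in probability. Throughout, $r:=n^{1/4}$.

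\section{Planar maps, their encodings and their limits}

\paragraph*{\bf Planar maps}
Maps have at least one edge, may have loops and multiple edges, and are rooted at a corner. Dividing the weight of each rooted map by $2\ed(M)$ amounts to counting unrooted maps with the inverse of their number of automorphisms.

The quadrangulation $Q(M)$ has a black vertex for each vertex of $M$, a white vertex for each face, and an edge for each corner. Its faces correspond to the edges of $M$. Hence $d_{Q(M)}\le2d_M$ on black vertices.

\paragraph*{\bf Enumeration of $3$-connected maps}
Bender and Wormald~\cite{BW} showed that the number of rooted $3$-connected maps with $i+1$ vertices and $j+1$ faces is asymptotic to
\[
\frac{1}{3^5ij}\binom{2i}{j+3}\binom{2j}{i+3},
\]
uniformly as $\max(i,j)\to\infty$. The exponential growth rate is a concave function of $i/(i+j)\in[1/3,2/3]$, with negative second derivative and infinite slopes at the endpoints. Stirling's formula therefore gives $y_x>0$ and $\alpha\in\,]1/3,2/3[$ such that the weights $w(K):=x^{\ve(K)}y_x^{\ed(K)}$ satisfy
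\begin{equation}\label{eq:wm}
w_m:=\sum_{\ed(K)=m}w(K)\sim cm^{-5/2},\qquad
\Prb{|\ve(\mK_m)-\alpha m|>m^{3/5}}\le Ce^{-cm^{1/5}}.
\end{equation}

\paragraph*{\bf Labelled trees}
A labelled tree is a plane tree with integer labels $\ell$ that vanish at the root and change by at most one along edges. Vertices with even label are black, the others white. Add a vertex $v_*$ with label $\min\ell-1$. Join each corner by an \emph{arc} to its \emph{successor}: the next corner in cyclic contour order whose label is smaller by one, or $v_*$ if there is none. The arcs cross neither each other nor the tree. They form a quadrangulation $Q$ with $d_Q(u,v_*)=\ell(u)-\ell(v_*)$.

Marking the arc from the root corner gives the Cori--Vauquelin--Schaeffer bijection, see~\cite{CMS} or~\cite[Sec.~2.2]{CFGN}. It matches labelled trees having at least one edge with pairs $(M,v_*)$, where $v_*$ is a vertex of $Q(M)$ and the root corner of $M$ is \emph{descending}, that is, its white end is closer to $v_*$ than its black end.

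Choose $A,B>0$ with $1-2A-2B=2\sqrt{AB}$ such that
\[
a:=A(1-A-2B),\qquad b:=B(1-B-2A)
\]
satisfy $a/b=x$. This is possible because $a/b=t^3(t+2)/(1+2t)$ for $t=\sqrt{A/B}$. Let $\mT$ be the following random labelled tree. A black vertex has $k$ children with probability $(1-A-2B)(A+2B)^k$, and their label increments are independently $-1,0,1$ with probabilities proportional to $B,A,B$. For white vertices, exchange $A$ and $B$. A given tree with $i$ black and $j$ white vertices has probability $a^ib^j/A$. So its probability is within constant factors of the weight
\[
W(M):=a^{\ve(M)}b^{\fa(M)}
\]
of the map that it encodes.

The relation between $A$ and $B$ says that the mean matrix has spectral radius one. Hence the black vertices of $\mT$ form a critical aperiodic Bienaym\'e--Galton--Watson tree with exponential moments. Write $|\mT|$ for their number. By the cycle lemma, $k$ independent copies have $j$ black vertices in total with probability $(k/j)\Prb{S_j=-k}$, for a centred random walk $S$. Thus $\Prb{|\mT|=j}\sim cj^{-3/2}$ and
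\begin{equation}\label{eq:forest}
\Prb{|\mT_1|+\dots+|\mT_k|=j}\le C\min\left(kj^{-3/2},\,j^{-1}\right).
\end{equation}
For the second bound, note that one half of the walk moves by at least $k/2$, which has probability $O(\sqrt j/k)$, while the other half has point probabilities $O(j^{-1/2})$.

Assign each white vertex to its last black ancestor. The sizes of these groups are independent and identically distributed, with exponential moments. Pointing a map at its root face and using Chernoff's bound, we get a constant $\kappa$ with
\begin{equation}\label{eq:edges}
\sum_{M:\ \ve(M)=j,\ |\ed(M)-\kappa j|>t}W(M)\le C\exp\left(-c\min(t,t^2/j)\right).
\end{equation}
The total weight $W_n$ of maps with $n$ vertices satisfies
\begin{equation}\label{eq:Wn}
W_n\asymp n^{-5/2}.
\end{equation}
Indeed, each black vertex other than $v_*$ has a descending corner. So, on average over the rootings of $M$, between $(\ve(M)-1)/2$ and $\ed(M)+2$ pointings make the root descending. This gives $nW_n=O(n^{-3/2})$ and, with~\eqref{eq:edges}, $n(W_n+W_{n+1})\ge cn^{-3/2}$. Adding a leaf shows that $W_{n+1}\ge aW_n$.

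\paragraph*{\bf Scaling limit of Boltzmann maps}
Let $\mM_n$ be a map with $n$ \emph{vertices}, drawn with probability proportional to $W$. By Euler's formula it is a Boltzmann map with face weights $q_k=x^{-1}a^{k/2}$. By~\cite[Sec.~5]{St22}, the sequence $(x^{-1}z^k)_k$ is regular critical for some $z$. Necessarily $z=\sqrt a$, since for both values the total weight of maps with a given number of edges has exponential growth rate one. Addario-Berry and Albenque~\cite{AA21} proved that regular critical Boltzmann maps conditioned on their number of vertices converge to the Brownian sphere. That is, for some $c_{\mM}>0$,
\begin{equation}\label{eq:source}
\left(\mM_n,\ c_{\mM}r^{-1}d_{\mM_n},\ \nu_{\mM_n}\right)\convd\BS
\end{equation}
in the Gromov--Hausdorff--Prokhorov sense.

The measure $\mu_{\mathbf M}$ has full support and no atoms, and $\mathbf M$ is homeomorphic to the $2$-sphere~\cite{LGP}. Consequently, for all $\delta,\epsilon>0$ there is $\theta>0$ such that, for large $n$, the following hold with probability at least $1-\epsilon$.
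\begin{itemize}
\item[(B1)] In $\mM_n$, all balls of radius $\delta r$ have at least $\theta n$ vertices, and all balls of radius $\theta r$ have at most $\delta n$ vertices.
\item[(B2)] If $S$ is a union of two vertex sets of diameter at most $\theta r$, then all vertices at distance at least $\delta r$ from $S$ lie in one component of $\mM_n-S$.
\end{itemize}
To see (B2), make~\eqref{eq:source} almost sure by Skorokhod's theorem. A sphere minus two points is path-connected, and a path in it is approximated by paths in $\mM_n$ that stay at a macroscopic distance from the two points.

\section{Bounds for Boltzmann planar maps}

\begin{lemma}\label{le:tame}
There is a constant $C_0$ with the following property. Call $M$ \emph{$L$-tame} if every simple path $u_0f_1u_1\cdots f_ku_k$ in $Q(M)$ with black ends satisfies $\sum_i\deg f_i\le C_0k+L$. Then
\[
\sum_{M\text{ not $L$-tame}}W(M)/\ed(M)\le Ce^{-cL}.
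\]
Moreover, the maps whose root face or root vertex has degree at least $d$ have total weight at most $Ce^{-cd}$.
\end{lemma}

\begin{proof}
Let $\Omega_k$ be the set of maps with a marked directed simple path of $k$ edges such that the $2k$ faces on the sides of these edges are distinct. Let $d_1,\dots,d_{2k}\ge2$ be the degrees of these faces. Slitting the path open is an injection into rooted maps that adds $k-1$ vertices and one face. Hence $W(\Omega_k)\le C^k$.

Suppose that $d_j\ge d\ge2$. Draw a chord in the $j$th face so that the part along the path edge has degree exactly $d$, with the chord immediately preceding the path edge. This operation is injective, multiplies the weight by $b$, and preserves the other $d_i$. So, for any condition $\cE$ on the other degrees,
\[
W(d_j=d,\ \cE)\ge b\,W(d_j\ge d,\ \cE),
\]
that is, $W(d_j\ge d+1,\cE)\le(1-b)W(d_j\ge d,\cE)$. Iterating in each coordinate, a prescribed degree vector has weight at most $C^k(1-b)^{\sum_j(d_j-2)}$. Summing over such vectors gives
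\[
W\Big(\sum\nolimits_jd_j>s\Big)\le C^k(1-b)^{s/2}.
\]
Given a path as in the statement, draw an edge $u_{i-1}u_i$ through each $f_i$. This is an injection into $\Omega_k$ that multiplies the weight by $b^k$, and $\sum_jd_j\ge\sum_i\deg f_i$. Take $s=C_0k+L$ with $C_0$ large and sum over $k$.

The same chord argument applies to the root face, and by duality to the root vertex.
\end{proof}

By~\eqref{eq:edges} and~\eqref{eq:Wn}, $\mM_n$ is $\log^2n$-tame w.h.p. Walking around faces shows that an $L$-tame map satisfies
\begin{equation}\label{eq:bilip}
d_M\le C_0d_{Q(M)}+L .
\end{equation}

\begin{lemma}\label{le:measures}
In $(\mM_n,r^{-1}d_{\mM_n})$, the Prokhorov distance between $\mu_{\mM_n}$ and $\nu_{\mM_n}$ tends to zero in probability.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$. Let $M$ have $n$ vertices and at most $2\kappa n$ edges. Let $U$ be a non-empty proper vertex set with $j\le n^{4/5}$ edges leaving it. Delete these edges. Using at most $j$ bridges, join the components inside $U$ into a rooted map $M_1$ and the others into a rooted map $M_2$ (here we allow single vertices).

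We recover $M$ from $(M_1,M_2)$ by $O(j)$ deletions and insertions of edges and a choice of root. So each pair arises from $e^{o(n)}$ maps, and $W(M)\le e^{o(n)}W(M_1)W(M_2)$. By~\eqref{eq:edges} applied to $M_1$, w.h.p.\ every such set $U$ in $\mM_n$ spans $\kappa|U|\pm\epsilon n$ edges. Thus $\mu_{\mM_n}(U)-\nu_{\mM_n}(U)\convp0$ uniformly over these sets.

For any vertex set, the neighbourhoods of radii $0,1,\dots,\lfloor\epsilon r\rfloor$ have disjoint edge boundaries. One of them therefore has $O(n^{3/4})$ boundary edges, and the claim follows.
\end{proof}

\section{The $3$-connected core}

\subsection{Core size}

Let $K$ be a $3$-connected component of a connected planar graph $G$, in the sense of Tutte's decomposition~\cite{Tu66}. Then $G$ arises from $K$ by replacing each edge with an \emph{edge piece}, a connected graph with two poles, and each vertex with a \emph{vertex piece}, a rooted connected graph. On $K$, the distance $d_G$ is the path metric in which each edge has as its length the distance between the poles within its piece.

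We give each component a uniformly chosen rooted embedding, compatible with that of $G$ if $G$ is a map. The \emph{size} of $G$ is its number of vertices, except in the proof of Corollary~\ref{co:nonsep}, where it is the number of edges. Poles do not count towards the size of an edge piece, so that sizes of pieces add up.

\begin{definition}
Random graphs or maps $\mG_n$ of size $n$ follow a \emph{core scheme} with weight $x$ if there are a random edge piece, a random vertex piece, and numbers $y>0$ and $g_n\asymp n^{-7/2}$ with the following properties. Write $\xi$ and $\zeta$ for the sizes of the two pieces, $\iota_0$ for the distance between the poles, and $S_K$ for the total size of independent pieces placed on the edges and vertices of $K$.
\begin{itemize}
\item[(C1)] The expected number $\Lambda_n(\cE)$ of $3$-connected components of $\mG_n$ that lie, together with their pieces, in a set $\cE$ is
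\[
\Lambda_n(\cE)=\frac1{g_n}\sum_K\frac{x^{\ve(K)}y^{\ed(K)}}{\ed(K)}\,\Prb{(K,\text{independent pieces})\in\cE,\ S_K=n}.
\]
\item[(C2)] $\Prb{\xi>k}\sim ck^{-3/2}$, and the support of $\xi$ contains two consecutive integers. Either $\zeta$ is constant or $\Prb{\zeta>k}\sim c'k^{-3/2}$.
\item[(C3)] $\iota_0$ is admissible, and $\Prb{\iota_0=1,\xi=k}\ge c\,\Prb{\xi=k}$ for all $k$.
\item[(C4)] For some $\delta>0$, w.h.p.\ $\mG_n$ has a $3$-connected component with at least $\delta n$ edges.
\end{itemize}
\end{definition}

There are at most $n$ components. Multiplying (C1) by $g_n$ and summing over $n$ therefore gives
\begin{equation}\label{eq:finite}
\sum_Kx^{\ve(K)}y^{\ed(K)}/\ed(K)<\infty .
\end{equation}
Let $\cK(\mG_n)$ be the $3$-connected component with the most edges. Let $\phi$ be the density of a centred spectrally positive $3/2$-stable law. It is continuous and positive, and its Fourier transform has no zeros.

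\begin{proposition}\label{pro:scheme}
In a core scheme we have $y=y_x$, and $\cK(\mG_n)$ is unique w.h.p. Moreover:
\begin{itemize}
\item[(a)] There are $\beta,\sigma>0$ such that $\cK(\mG_n)$ is within total variation distance $o(1)$ of $\mK_{N_n}$, where $N_n$ is independent of $(\mK_m)_m$ and $\Prb{N_n=m}$ is proportional to $\phi((\beta n-m)/(\sigma n^{2/3}))$ for $m\ge8$.
\item[(b)] A property that holds w.h.p.\ for $\mK_{N_n}$ with independent copies of $\iota_0$ on its edges also holds w.h.p.\ for $\cK(\mG_n)$ with its pole distances.
\item[(c)] If the random edge piece or vertex piece lies in a set with probability $o(1/n)$, then w.h.p.\ no corresponding piece of $\cK(\mG_n)$ lies in this set.
\item[(d)] Up to $o(1)$ in total variation, given $\cK(\mG_n)$, the edge pieces are exchangeable and so are the vertex pieces.
\end{itemize}
\end{proposition}

\begin{proof}
By~\eqref{eq:finite} we have $y\le y_x$. If $y<y_x$, then (C1) contradicts (C4). So $y=y_x$. The restriction $\Lambda_n'$ of $\Lambda_n$ to components with at least $\delta n$ edges is
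\[
\Lambda'_n(\cE)=\sum_{\delta n\le m\le3n}\frac{w_m}{mg_n}\,\Prb{(\mK_m,\text{independent pieces})\in\cE,\ S_{\mK_m}=n}.
\]
The factors $w_m/(mg_n)$ are bounded. By~\eqref{eq:wm} we may discard all $K$ with $|\ve(K)-\alpha m|>m^{3/5}$. Put $1/\beta=\Exb\xi+\alpha\Exb\zeta$. For the remaining $K$, Gnedenko's local limit theorem~\cite[Thm.~4.2.1]{IL} gives, uniformly and for some $\sigma_0>0$,
\begin{equation}\label{eq:llt}
\sigma_0m^{2/3}\,\Prb{S_K=n}=\phi\left(\frac{n-m/\beta}{\sigma_0m^{2/3}}\right)+o(1).
\end{equation}

Suppose that $t:=|m-\beta n|>Rn^{2/3}$, and split the pieces into two halves. If $S_K=n$, then one half deviates from its mean by at least $ct$. By truncation and Chebyshev's inequality this has probability $O(nt^{-3/2})$. The other half has point probabilities $O(n^{-2/3})$. Summing over $m$, these terms have mass $O(R^{-1/2})$. We may thus restrict to the window $|m-\beta n|\le Rn^{2/3}$ and let $R\to\infty$ at the end.

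Requiring some piece to lie in a set of probability $o(1/n)$ leaves mass
\[
O(Rn^{2/3})\cdot O(n)\cdot o(1/n)\cdot O(n^{-2/3})=o(1)
\]
in the window. This applies to pieces of size larger than $n^{3/4}$. If two components have at least $\delta n$ edges, then each lies in such a piece of the other. With (C4), this shows that $\Lambda_n'$ is within $o(1)$ of the law of $\cK(\mG_n)$ and its pieces. Uniqueness, (c) and (d) follow. The factor $w_m/(mg_n)$ is asymptotically constant across the window, so~\eqref{eq:llt} gives (a).

By (C3), we may generate $(\iota_0,\xi)$ by flagging the edge with some fixed probability $c$, in which case $\iota_0=1$ and the size is a fresh copy of $\xi$. Except with exponentially small probability, at least $cm/2$ edges are flagged. Given everything but their sizes, the event $S_K=n$ then has probability $O(n^{-2/3})$. Since $\Prb{N_n=m}\ge c_Rn^{-2/3}$ in the window, (b) follows.
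\end{proof}

The next lemma is the exchangeability argument of Addario-Berry and Wen~\cite{AW}, see also~\cite[Sec.~5]{St26}. We write $\approx$ between random measures on a rescaled graph if their bounded Lipschitz distance tends to zero in probability. For probability measures this is equivalent to the same statement for the Prokhorov distance.

\begin{lemma}\label{le:exch}
In a core scheme, suppose that $\cK=\cK(\mG_n)$ with the metric $r^{-1}d_\cK$ is tight in the Gromov--Hausdorff sense. Give its edges masses $m_e\ge0$ that are exchangeable given $\cK$, with $\sum_em_e\le1$ and $\max_em_e\convp0$. Split each mass equally between the two endpoints. The resulting measure is $\approx(\sum_em_e)\mu_\cK$. The analogous statement holds for masses on vertices and $\nu_\cK$.
\end{lemma}

\begin{proof}
Partition $\cK$, as a function of $\cK$ alone, into $O_p(1)$ sets of diameter at most $\epsilon r$. Condition on $\cK$ and on the unordered masses. The mass of a part $U$ has mean $(\sum_em_e)\mu_\cK(U)$. Its variance under a uniform permutation is at most $\sum_em_e^2\le\max_em_e$. Apply Chebyshev's inequality and let $\epsilon\to0$. Vertices are treated in the same way.
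\end{proof}

\subsection{The core of the Boltzmann map}

By~\eqref{eq:edges}, reweighting $\mM_n$ by $1/\ed(\cdot)$ changes its law by $o(1)$ in total variation. We do so whenever we apply Proposition~\ref{pro:scheme} to it.

\begin{lemma}\label{le:mapscheme}
The reweighted maps $\mM_n$ follow a core scheme with weight $x$.
\end{lemma}

\begin{proof}
A \emph{network} is a rooted non-separable map with at least two edges whose root edge has been deleted; the ends of that edge are its poles. An edge piece is a network with a possibly empty map inserted in the corner after each half-edge. Its weight is $a$ per non-pole vertex and $b$ per inner face. Vertex pieces are single vertices. Euler's formula and~\eqref{eq:Wn} give (C1), with $y$ equal to $b$ times the total weight of the edge pieces.

Adding an edge between the poles embeds edge pieces into rooted maps. Conversely, any rooted map may be inserted in a corner of a single edge. Hence $\Prb{\xi=k}\asymp k^{-5/2}$. The generating function of $\xi$ is algebraic, as are those of maps and of non-separable maps counted by vertices and faces~\cite{Tu68,BT}. Its second derivative has order $(1-s)^{-1/2}$ as $s\uparrow1$, and is therefore asymptotic to $c(1-s)^{-1/2}$. Karamata's theorems~\cite{BGT} give (C2).

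Adding an edge between the poles also gives the inequality in (C3). The variable $\iota_0$ is at most the degree of a face along this edge, so it is admissible by Lemma~\ref{le:tame}.

For (C4), put $\epsilon=1/20$. By (B1) and (B2), w.h.p.\ the removal of any two vertices leaves a component with at least $(1-\epsilon)n$ vertices. Orient the edges of the block tree towards these large components and take a sink, which is a block. Do the same in Tutte's tree of this block. The sink is not a bundle of parallel edges, as the large component would lie in one of its branches. It is not a cycle, since all its pieces are small and two of its vertices would split $\mM_n$ into parts with at most $(1/2+3\epsilon)n$ vertices. So it is a $3$-connected component all of whose pieces have size at most $\epsilon n$.

If $\ed(K)\le\delta n$ and $\delta$ is small, then $\Exb{S_K}\le n/2$. The sizes truncated at $\epsilon n$ have total variance $O(n^{3/2})$. Bennett's inequality gives
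\[
\Prb{S_K=n,\ \text{all sizes}\le\epsilon n}\le(Cn^{-1/2})^{1/(2\epsilon)}=o(g_n).
\]
By (C1) and~\eqref{eq:finite}, the component found above has more than $\delta n$ edges w.h.p.
\end{proof}

\begin{lemma}\label{le:mapcore}
Let $\cK=\cK(\mM_n)$. All vertices of $\mM_n$ are within distance $o_p(r)$ of $\cK$, and $\nu_{\mM_n}\approx\nu_\cK\approx\mu_\cK$ in $(\mM_n,r^{-1}d_{\mM_n})$.
\end{lemma}

\begin{proof}
The numbers of vertices and edges of a piece have finite mean. By Proposition~\ref{pro:scheme}(c), their maxima are $o_p(n)$. By (B1), every vertex is thus within $o_p(r)$ of a pole of its piece. Chernoff's bound along one geodesic for each pair of vertices, together with Proposition~\ref{pro:scheme}(b), shows that w.h.p.
\[
d_\cK\le d_{\mM_n}\le Cd_\cK+\log^2n\quad\text{on }\cK.
\]
So Lemma~\ref{le:exch} applies, and its conclusion holds for the metric of $\mM_n$. It gives $\mu_{\mM_n}\approx\mu_\cK$ and $\nu_{\mM_n}\approx t\nu_\cK+(1-t)\mu_\cK$, where $t=\ve(\cK)/n\convp\alpha\beta>0$. Now use Lemma~\ref{le:measures}.
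\end{proof}

\begin{lemma}\label{le:degree}
We have $\Prb{\Delta(\mK_m)\ge d}\le Cm^{7/2}e^{-cd}$.
\end{lemma}

\begin{proof}
Inserting pieces does not decrease degrees, and $M$ has at most $\ed(M)$ components. Summing (C1) over $n$ gives
\[
\frac{w_m}{m}\,\Prb{\Delta(\mK_m)\ge d}\le C\sum_{\Delta(M)\ge d}W(M)\le C{\sum}'\,\ed(M)W(M).
\]
The last sum is over maps whose root face or root vertex has degree at least $d$. By~\eqref{eq:edges} and~\eqref{eq:Wn} we have $\sum_M\ed(M)^{5/4}W(M)<\infty$. Apply H\"older's inequality and Lemma~\ref{le:tame}.
\end{proof}

\section{First-passage percolation on the core}

This section is devoted to the following comparison.

\begin{proposition}\label{pro:fpp}
For every admissible $\iota$ there is a constant $\gamma=\gamma(\iota)>0$ with
\[
r^{-1}\max_{u,v\in\cK(\mM_n)}\left|d^\iota_{\cK(\mM_n)}(u,v)-\gamma\,d_{Q(\mM_n)}(u,v)\right|\convp0 .
\]
\end{proposition}

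\subsection{Levels of labelled trees}

We work with two kinds of graphs. The first is the quadrangulation $Q$ of a finite labelled tree with root $v_0$. We write $D=d_Q(v_0,v_*)=-\ell(v_*)$.

The second is the half-plane $\mH$. Hang independent copies $(\mT_i)_{i\in\mathbb Z}$ of $\mT$ from a horizontal line, with roots $o_i$, and concatenate their contours. Each contour starts and ends with a corner at the root. Join each corner to its successor by an arc below the line. Trees reaching any given negative label occur on both sides, so $\mH$ is well defined and locally finite.

In both graphs, each unordered pair of black vertices receives an independent copy of $\iota$ as its \emph{length}.

The \emph{depth} $\dep(u)$ is minus the smallest label on the ancestral line of $u$, and $\dep(v_*)=D$. An \emph{$h$-root} is a vertex with label $-h$ that has no strict ancestor with that label. The subtrees at the $h$-roots are the \emph{$h$-trees}, listed in contour order. Apart from $v_*$, they consist of exactly the vertices of depth at least $h$.

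Let $\cF_h$ be generated by the forest with all strict descendants of $h$-roots removed, and by the lengths between vertices of depth less than $h$. For $\mT$ and for $\mH$, and for even $h$, the $h$-trees are independent copies of $\mT$ given $\cF_h$.

Labels change by at most one along the contour. So, for $h<D$, an arc starting at depth at least $h$ ends at depth at least $h$. Likewise, an arc from depth less than $h$ to depth at least $h$ starts at depth $h-1$ and ends at an $h$-root. In particular, depth increases by $0$ or $1$ along each arc.

The \emph{ray} from a corner is the path of its iterated successors. The ray from a vertex starts at its first corner. If $g_0,g_1,\dots$ is the ray from an $h$-root, then $\dep(g_j)=-\ell(g_j)=h+j$.

Let $Z_h$ be the number of $h$-roots, and let $p_h=\Prb{Z_h>0}$ for the tree $\mT$.

\begin{lemma}\label{le:levels}
The following hold for $\mT$, with $h$ and $s$ even.
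\begin{itemize}
\item[(a)] $p_h\asymp h^{-2}$.
\item[(b)] $\Prb{Z_h\ge k}\le C/k$. For each $k$ there is $h\ge2$ with $\Prb{Z_h\ge k}\ge c/k$.
\item[(c)] The probability that two $4$-trees reach label $-s$ is $o(p_s)$ as $s\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Define $p'_j$ like $p_j$, with $A$ and $B$ exchanged. Decomposing at the root gives, for $j\ge1$,
\[
(1-A-2B)\frac{p_j}{1-p_j}=Ap_j+B(p'_{j-1}+p'_{j+1}),
\]
together with the symmetric equation. Put $u_j=\sqrt A\,p_j$ for even $j$ and $u_j=\sqrt B\,p'_j$ for odd $j$. Since $1-A-2B=A+2\sqrt{AB}$, we get
\[
cu_j^2\le u_{j-1}-2u_j+u_{j+1}\le Cu_j^2,\qquad u_j\to0 .
\]
The sequence $\psi_j=R(j+1)^{-2}$ has second difference of order $\psi_j^2/R$. So $u-\psi$ cannot have a positive maximum if $R$ is large, and $\psi-u$ cannot if $R$ is small. This proves (a).

Take an even $j\asymp\sqrt k$. Given $Z_h\ge k$, some $h$-tree reaches label $-h-j$ with probability at least $c$. Hence $c\,\Prb{Z_h\ge k}\le p_j\le C/k$. For the lower bound, use $p_{2h}\le\Prb{Z_h\ge k}+kp_h^2$ with $h$ a large multiple of $\sqrt k$.

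Finally, $\Exb{1-(1-p_{s-4})^{Z_4}}=p_s\le p_{s-4}$, so $\Exb{Z_4}\le1$ by Fatou's lemma. The probability in (c) is at most $\Exb{\min(Z_4p_{s-4},Z_4^2p_{s-4}^2)}$. This is $o(p_s)$ by dominated convergence.
\end{proof}

\subsection{A local description of the core}

A \emph{short cycle} is a simple cycle of length $2$ or $4$. In $Q$ we require it to avoid $v_*$. Its \emph{inside} is the open side that is bounded (in $\mH$) or does not contain $v_*$ (in $Q$).

An arc \emph{passes over} the corners strictly between its start and its end. A curve from a corner to infinity, or to $v_*$, may be drawn so that it crosses exactly the arcs passing over this corner. This gives the \emph{parity rule}: a vertex not on a cycle is inside it if and only if an odd number of arcs of the cycle pass over its first corner.

Any finite stretch of trees of $\mH$ also occurs as the sequence of $2$-trees of a finite tree. Hence all faces of $\mH$ at vertices of depth at least $2$ are bounded quadrangles.

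A vertex is \emph{hidden} if it is inside a short cycle, and \emph{exposed} otherwise. A \emph{link} is a pair of distinct exposed black vertices with two distinct common neighbours. A \emph{face walk} is a sequence of black vertices in which consecutive ones share a quadrangular face. In $Q=Q(M)$ this is just a walk in $M$.

We call $Q=Q(M)$ \emph{anchored} if $v_0$ and $v_*$ are vertices of a $3$-connected component $K$ of $M$.

\begin{lemma}\label{le:local}
In an anchored $Q$, at depths at most $D-3$, the exposed black vertices and the links are exactly the vertices and edges of $K$. At these depths, and everywhere in $\mH$, the following hold.
\begin{itemize}
\item[(a)] If $u$ is inside a short cycle, then all depths on the cycle are within $2$ of $\dep(u)$.
\item[(b)] Every black vertex on the ray from an $h$-root is within distance $2$ of an exposed black vertex.
\item[(c)] Deleting the hidden vertices and immediate repetitions from a face walk with exposed ends leaves a walk along links.
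\end{itemize}
\end{lemma}

\begin{proof}
Let $Q$ be anchored. A short cycle meets $M$ in at most two vertices, so it cannot separate two vertices of $K$. Thus all vertices of $K$ are exposed. Any other black vertex $u$ lies in an edge piece, which is bounded by a $4$-cycle through its poles. This cycle hides $u$ unless $v_*$ is a pole. In that case the ancestral line of $u$ meets the cycle, and so $\dep(u)\ge D-2$.

The faces of $M$ are those corresponding to faces of $K$ and the inner faces of pieces. By $3$-connectivity, two vertices of $K$ share two faces of $M$ exactly when they are adjacent in $K$. This proves the first claim, and (c) for $Q$.

For (a), note that $v_0$ and the $o_i$ are exposed. So the ancestral line of $u$ meets the cycle, at depth at most $\dep(u)$. The ray from $u$ meets it at depth at least $\dep(u)$. The cycle has diameter at most $2$.

Next we show that in $\mH$ the vertices of a short cycle $\Gamma$ with maximal inside are exposed. Suppose that $u\in\Gamma$ is inside a short cycle $\Gamma'$. Let $F,F'$ be the sets of faces inside $\Gamma,\Gamma'$, and let $\partial$ denote the edge boundary. The subgraph $\partial(F\cap F')$ is bipartite, has even degrees, and contains both edges of $\Gamma$ at $u$. So it has at least $|\Gamma|$ edges. From
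\[
|\partial(F\cup F')|+|\partial(F\cap F')|\le|\Gamma|+|\Gamma'|
\]
we get $|\partial(F\cup F')|\le4$. Since $F\cup F'$ is connected in the dual, it lies inside one short cycle. This contradicts maximality, as $F'$ contains all faces at $u$.

A short cycle around a face at a vertex $u$ meets the ancestral line of $u$, so there are only finitely many. Hence each hidden vertex and each quadrangular face lies inside a maximal short cycle. For (c), take such a cycle around the face used by a step from an exposed vertex $u$. Then $u$ lies on the cycle, and the walk stays inside until it next meets the cycle. It does so at $u$ or at a vertex linked to $u$.

For (b), we have seen in both settings that a hidden black vertex is inside a short cycle whose black vertices are exposed. By (a), the ray meets this cycle within two steps. If it does so after one step, move on to a black neighbour on the cycle.
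\end{proof}

\subsection{Crossings}

Choose $C_1$ such that a sum of $p$ independent copies of $\iota$ exceeds $C_1p+L$ with probability at most $e^{-cL}$, for all $p$ and $L$. Put
\[
\lambda:=C_0C_1+2C_1+2 .
\]
Let $h$ and $m\ge20$ be even, with $h+m<D$ in the case of $Q$. Let $o$ be an $h$-root. The \emph{layer} is the subgraph induced by the depths in $[h,h+m[$. A \emph{crossing} from $o$ is a walk along links such that
\begin{itemize}
\item its vertices have depths in $[h+4,h+m-4]$,
\item it starts within distance $8$ of $o$ in the layer,
\item it ends at a label at most $-h-m+8$.
\end{itemize}
The \emph{zone} of $o$ is the ball of radius $3\lambda m$ around $o$ in the layer. It is equipped with its labels and depths relative to $o$, its lengths, and the record of which arcs pass over which corners.

\begin{lemma}\label{le:zone}
The crossings from $o$ of length at most $\lambda m$ are determined by the zone of $o$, by the same rule in $\mH$ and in an anchored $Q$.
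\end{lemma}

\begin{proof}
Since $\iota\ge1$, such a crossing stays within distance $2\lambda m+8$ of $o$ in the layer. Let $u$ be a vertex in this range, with depth in $[h+4,h+m-4]$, that is inside a short cycle. By Lemma~\ref{le:local}(a), the cycle lies in the layer and avoids the ancestral line of $o$. So $o$ is outside it, and the cycle meets every path from $o$ to $u$. Hence the cycle lies in the zone, where the parity rule detects it.
\end{proof}

The \emph{window} of $o$ consists of the $2m^4+1$ consecutive $h$-trees centred at $o$. It is \emph{sealed} if, on each side of $o$, at least $3\lambda m+2$ of these trees reach label $-h-m$. No arc of the layer passes over a corner with this label, so no such arc jumps over one of these trees. A sealed window therefore determines the zone.

If the window is sealed, let $X_m(o)$ be the minimum of $\lambda m$ and the lengths of all crossings from $o$. Otherwise put $X_m(o)=\lambda m$. This is an $\cF_{h+m}$-measurable function of the window and its lengths. We use the same function in any $Q$ with $Z_h>2m^4$, anchored or not. In $\mH$ we write $X_m=X_m(o_0)$.

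Consider a path with $s$ arcs and exposed black ends, whose white vertices have least depth $i$ and greatest depth $j$. We call it \emph{$L$-traceable} if its ends are joined by a walk along links, with depths in $[i-1,j+1]$, of length at most $\lambda(s+L)/2$. In an anchored $Q$, we use the vertices and edges of $K$ in this definition, at all depths.

\begin{lemma}\label{le:trace}
\begin{itemize}
\item[(a)] In $\mH$, the following holds with probability $1-O(1/m)$. The window of $o_0$ is sealed. Every path with exposed black ends that has depths in $[4,m-4]$ and stays within distance $3\lambda m-1$ of $o_0$ in the layer is $\log^2m$-traceable.
\item[(b)] Point $\mM_n$ at a uniform vertex $v_*$. With high probability, if the root is descending and $v_0,v_*\in\cK(\mM_n)$, then every path in $Q(\mM_n)$ with ends in $\cK(\mM_n)$ is $\log^2n$-traceable.
\end{itemize}
\end{lemma}

\begin{proof}
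Put $L=\log^2m$. By Lemma~\ref{le:levels}(a), the window is sealed with probability $1-O(e^{-cm^2})$. The tree $\mT$ has more than $k$ vertices with probability $O(k^{-1/2})$. So the window has at most $m^{10}$ vertices with probability $1-O(1/m)$.

Let $q$ be the probability that the window is sealed and some simple path in the stated region violates the inequality defining $L$-tameness. Choose $h$ with $\Prb{Z_h>2m^4}\ge cm^{-4}$. Given this event, the first $2m^4+1$ of the $h$-trees of $\mT$ are distributed like the window. A violation there makes the map of $\mT$ fail to be $L$-tame. By Lemma~\ref{le:tame},
\[
cm^{-4}q\le\Prb{\mT\text{ has more than }m^{10}\text{ vertices}}+Cm^{20}e^{-cL}=O(m^{-5}).
\]
Thus $q=O(1/m)$.

Outside these events, take a path as in (a), make it simple, and walk around its white vertices. By Lemma~\ref{le:local}(c) we get a walk with at most $C_0s/2+L$ links and depths in the required range. Now, for each pair of vertices of the window and each range of depths, fix a connecting walk with fewest links in that range, without looking at the lengths. There are $O(m^{22})$ such walks. With probability $1-O(m^{22}e^{-cL})$, each has length at most $C_1p+L$, where $p$ is its number of links. This proves (a), by the choice of $\lambda$.

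Part (b) follows in the same way, since $\mM_n$ is $\log^2n$-tame w.h.p., and a walk in $\mM_n$ between vertices of $\cK(\mM_n)$ restricts to a walk in $\cK(\mM_n)$.
\end{proof}

\subsection{The time constant}

We chain crossings by the following \emph{exploration}, in $\mH$ or in the quadrangulation of $\mT$. Let $h_0$ be even, put $h_j=h_0+jm$, and start from an $\cF_{h_0}$-measurable $h_0$-root $z_0$. Put $Y_j=X_m(z_j)$. If $Y_j<\lambda m$, follow the ray from the end of a canonically chosen shortest crossing from $z_j$. Otherwise follow the ray from $z_j$. The first vertex with label $-h_{j+1}$ on this ray is an $h_{j+1}$-root, which we call $z_{j+1}$.

Both $Y_j$ and $z_{j+1}$ are $\cF_{h_{j+1}}$-measurable. Hence the $Y_j$ are independent copies of $X_m$. In the finite case we stop once $Z_{h_j}\le2m^4$, and extend $(Y_j)$ by independent copies.

Suppose that we are in $\mH$ or in an anchored $Q$, and that the paths used below are $L$-traceable, with $16\le L\le m$. Then there is a crossing from $z_j$ of length at most $Y_j$ that ends within distance $8$ of $z_{j+1}$. For $Y_j<\lambda m$ this holds by construction. For $Y_j=\lambda m$, let $(g_i)$ be the ray from $z_j$. Use Lemma~\ref{le:local}(b) to choose exposed black vertices within distance $2$ of $g_6$ and $g_{m-6}$, and trace the path that joins them along the ray.

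Consecutive crossings are joined by paths of at most $16$ arcs through $z_{j+1}$. Tracing these too, the first $J$ crossings merge into a walk along links of length at most
\begin{equation}\label{eq:chain}
Y_0+\dots+Y_{J-1}+J\lambda L .
\end{equation}

\begin{lemma}\label{le:time}
There is $\gamma\in[1/2,\lambda]$ such that $X_m/m\to\gamma$ in probability and in mean, as $m\to\infty$ along even integers.
\end{lemma}

\begin{proof}
Put $\gamma_m=\Exb{X_m}/m$. Let $m$ be large, let $m'\in[m^3,m^9]$ be even, and put $L=\log^2m'$. Explore $\mH$ from $o_0$ for $J=\lfloor m'/m\rfloor-1$ steps. Cross the remaining layer, of height less than $2m$, along the ray from $z_J$. All paths involved stay within distance $J(2\lambda m+16)+2m+20<3\lambda m'-1$ of $o_0$. So, on the event of Lemma~\ref{le:trace}(a) for $m'$, we obtain a crossing of height $m'$, and
\begin{equation}\label{eq:sub}
X_{m'}\le Y_0+\dots+Y_{J-1}+J\lambda L+2\lambda m .
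\end{equation}
Taking expectations gives $\gamma_{m'}\le\gamma_m+m^{-1/2}$. Iterating along $m,m^3,m^9,\dots$ yields $\gamma_{m'}\le\gamma_m+2m^{-1/2}$ for all even $m'\ge m^3$. Hence $\gamma_m$ converges to some $\gamma\le\lambda$. A link changes the label by at most $2$, so $\gamma\ge1/2$.

Applying Chebyshev's inequality in~\eqref{eq:sub}, with $m$ of order $(m')^{1/4}$, gives $X_{m'}/m'\le\gamma+o_p(1)$. These variables are bounded and their means tend to $\gamma$. So they converge to $\gamma$ in probability.
\end{proof}

\subsection{Distances in the finite map}

Point $\mM_n$ at a uniform vertex $v_*$. Write $\cK=\cK(\mM_n)$, $Q=Q(\mM_n)$ and $L=\log^2n$. We use the lengths on pairs of black vertices to define $d^\iota_\cK$. In this subsection $\mathbb P_n$ refers to this model and $\mathbb P$ to the unconditioned tree $\mT$.

Fix small $\delta,\theta>0$. Let $\cG$ be the event that
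\begin{itemize}
\item the root is descending, $v_0,v_*\in\cK$, and $D\le r/\delta$,
\item $\mM_n$ is $L$-tame and the conclusion of Lemma~\ref{le:trace}(b) holds,
\item (B1) and (B2) hold with parameters $\delta/2$ and $\theta$.
\end{itemize}
On $\cG$, the pointed map is encoded by a tree with $n-1$ black vertices. By~\eqref{eq:Wn}, each such tree has $\mathbb P_n$-probability at most $Cn^{3/2}$ times its $\mathbb P$-probability. If $h\le D-\delta r$, then by (B1) the $h$-trees contain at least $\theta n-1$ black vertices. Their exact number is determined by $\cF_h$ and $n$. So~\eqref{eq:forest} gives, for even $h\ge2$ and $\cB\in\cF_h$,
\begin{equation}\label{eq:ac}
\mathbb P_n\left(\cB\cap\cG\cap\{h\le D-\delta r\}\right)\le C_\theta\,\Exb{\mathbf 1_\cB\min(Z_h,r^2)} .
\end{equation}
The event $\cB$ may also depend on independent auxiliary randomness. Put $h_0=2\lceil\delta r/2\rceil$.

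\begin{lemma}\label{le:upper}
We have $\mathbb P_n\left(\cG,\ d^\iota_\cK(v_0,v_*)>\gamma D+10\lambda\delta r\right)\to0$.
\end{lemma}

\begin{proof}
If $D\le3\delta r$, it suffices to trace the ray from $v_0$. Otherwise take $m=2\lfloor r^{1/5}\rfloor$, and explore from the $h_0$-root on the ray from $v_0$. Let $J$ be maximal with $h_J\le D-\delta r$. By~\eqref{eq:ac}, the probability that $\cG$ holds and the exploration stops before step $J$ is at most
\[
C_\theta\sum_{\delta r\le h\le r/\delta}2m^4p_h=O(m^4/r)\to0 .
\]
By Hoeffding's inequality, the $\mathbb P$-probability that $\sum_{j<i}(Y_j-\Exb{X_m})>\delta r$ for some $i\le r/(\delta m)$ is $O(re^{-cr/m})$. This still tends to zero after multiplication by $n^{3/2}$. By Lemma~\ref{le:time}, the length~\eqref{eq:chain} is therefore at most $\gamma D+\delta r+o(r)$.

The two ends of this walk are joined to $v_0$ and $v_*$ by paths with at most $\delta r+m+10$ arcs each. Tracing these paths completes the proof.
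\end{proof}

\begin{lemma}\label{le:lower}
We have $\mathbb P_n\left(\cG,\ d^\iota_\cK(v_0,v_*)<\gamma D-10\lambda\delta r\right)\to0$.
\end{lemma}

\begin{proof}
Take $m=2\lfloor\theta'r\rfloor$, where $\theta'\in\,]0,\delta/2[$ is a constant so small that $20\lambda C_0m+L\le\theta r$ for large $n$. Put $s=2\lfloor\delta^2m/2\rfloor$. We consider the levels $h=h_0+jm$ with $h+m\le D-\delta r$. On $\cG$ their number is bounded. Fix one such $h$ and $\epsilon>0$. We first exclude three events, and then bound the time that a geodesic spends in the layer.

\emph{Exceptional events.}
By~\eqref{eq:ac} and Lemma~\ref{le:levels}(b), we may choose $R$ so that the event $Z_h>Rr^2$ contributes probability at most $\epsilon$. Assume from now on that $Z_h\le Rr^2$.

For a small $\eta>0$, put $k=\lceil\eta r^2\rceil$. Call every $k$th $h$-root, starting with the first, a \emph{grid root}. The grid roots cut the cyclic sequence of $h$-trees into at most $R/\eta+1$ stretches of at most $k$ trees. Call an $(h+4)$-tree \emph{deep} if it reaches label $-h-s$. By Lemma~\ref{le:levels}, the $\mathbb P$-probability that some stretch contains two deep trees is at most
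\[
p_h(R/\eta+1)\left((kp_s)^2+k\,o(p_s)\right)\le r^{-2}\left(C'\eta+o(1)\right),
\]
where $C'$ does not depend on $\eta$. By~\eqref{eq:ac} at level $h+m$, we may choose $\eta$ so that this event contributes at most $\epsilon+o(1)$.

For distinct grid roots $o,o'$, cut the cyclic sequence of $h$-trees just before $o'$. Extend it on both sides by independent copies of $\mT$, with independent lengths on all new pairs, and centre it at $o$. Given $\cF_h$, this yields a copy $\mH(o,o')$ of $\mH$. By Lemmas~\ref{le:trace} and~\ref{le:time}, with conditional probability $1-o(1)$, each of these boundedly many copies has a sealed window and satisfies $X_m\ge(\gamma-\delta^2)m$. Failure has $\mathbb P$-probability $o(p_h)=o(r^{-2})$. By~\eqref{eq:ac} at level $h+m$, it contributes $o(1)$.

\emph{Every root is close to a grid root.}
Assume that $\cG$ holds and none of these events occurs. Let $z$ be an $h$-root or an $(h+4)$-root. Its stretch has at most one deep tree. So, within the stretch, the label $-h-s$ is absent before the first corner of $z$ or absent after its last corner. The ray from that corner merges with the ray from a neighbouring grid root, at label $-h-s$ at the latest. This joins $z$ to a grid root by at most $2s$ arcs.

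The $h$-roots separate $v_0$ from $v_*$ in $\mM_n$, and lie at $d_{\mM_n}$-distance at least $\delta r/2$ from both. By (B2) and~\eqref{eq:bilip}, their $d_Q$-diameter exceeds $20\lambda m$. Hence for each grid root $o$ there is a grid root $o'$ with $d_Q(o,o')>5\lambda m$.

Compare the layer in $Q$ with the layer in $\mH(o,o')$. The only arcs of $Q$ that change are those passing over the cut, and they end on the ray from $o'$. New arcs either replace these, or come from the trees added on the left and end on the same ray. So every affected vertex is within $d_Q$-distance $m+1$ of $o'$. The zone of $o$ is therefore the same in both graphs. By Lemma~\ref{le:zone},
\begin{equation}\label{eq:grid}
\text{every crossing in $Q$ from a grid root has length at least }(\gamma-\delta^2)m .
\end{equation}

\emph{The geodesic.}
Take a $d^\iota_\cK$-geodesic from $v_0$ to $v_*$. Let $z$ be the vertex after its last visit to depths less than $h+4$. Let $z'$ be the first later vertex of depth at least $h+m-4$. Each edge of $\cK$ corresponds to two arcs through a white vertex, and roots at even levels are black. So $z$ is an $(h+4)$-root and $z'$ is an $(h+m-4)$-root.

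Let $o$ be a grid root whose ray $(g_i)$ merges with a ray from $z$ as above. Start at an exposed black vertex within distance $2$ of $g_6$, go down to the merging point, and go up to $z$. This path has at most $2s$ arcs, and its white vertices have depths in $[h+5,h+s]$. Trace it and append the part of the geodesic from $z$ to $z'$. The result is a crossing from $o$. By~\eqref{eq:grid}, the part from $z$ to $z'$ has length at least
\[
(\gamma-\delta^2)m-\lambda(s+L).
\]
The parts belonging to different levels are disjoint. Summing over the levels and using $D\le r/\delta$ gives $d^\iota_\cK(v_0,v_*)\ge\gamma D-10\lambda\delta r$ for large $n$. As $\epsilon$ was arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:fpp}]
Fix $\epsilon>0$. Call a pair $u,v\in\cK$ \emph{bad} if $|d^\iota_\cK(u,v)-\gamma d_Q(u,v)|>\epsilon r$. Apply Lemmas~\ref{le:upper} and~\ref{le:lower}, choosing first $\delta$ and then $\theta$ small. This shows that the probability that the root is descending and $(v_0,v_*)$ is bad tends to zero.

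The root corner is uniform given the unrooted map, and each vertex other than $v_*$ has a descending corner. Since $\ed(\mM_n)=O_p(n)$, the number of bad pairs is $o_p(n^2)$.

By (B1) and Lemma~\ref{le:mapcore}, for each $\delta>0$, with probability arbitrarily close to one, all balls of radius $\delta r$ in $\mM_n$ contain at least $cn$ vertices of $\cK$. Hence w.h.p.\ every pair is within $d_{\mM_n}$-distance $\delta r$, in each coordinate, of a pair that is not bad. We have $d_Q\le2d_{\mM_n}$, and the proof of Lemma~\ref{le:trace}(b) gives $d^\iota_\cK\le\lambda(d_Q+L)/2$ w.h.p. Letting $\delta$ and $\epsilon$ tend to zero completes the proof.
\end{proof}

\section{Transfer from mixtures to a fixed size}

\subsection{Smooth mixtures}

Let $N_n$, $\beta$, $\sigma$ and $\iota_0$ belong to the core scheme of $\mM_n$. Put
\[
c_{x,\iota}=\gamma(\iota)/\gamma(1),\qquad c_x=c_{\mM}\,c_{x,\iota_0}\,\beta^{1/4}.
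\]
Fix an admissible $\iota$. For a $3$-connected map $K$ with $m$ edges and independent edge lengths, let $\Xi(K)$ be the triple consisting of
\begin{itemize}
\item the measured metric space $(K,c_xm^{-1/4}d_K,\mu_K)$,
\item the Prokhorov distance between $\mu_K$ and $\nu_K$ in this space,
\item the number $m^{-1/4}\max|d^\iota_K-c_{x,\iota}d_K|$.
\end{itemize}
Theorem~\ref{te:main1} states that $\Xi(\mK_m)\convd\Xi_\infty:=(\mathbf M,0,0)$.

Apply Proposition~\ref{pro:fpp} to $\iota$ and to the constant $1$. This shows that the third coordinate of $\Xi(\mK_{N_n})$ tends to zero. The same holds for $\iota_0$. By Proposition~\ref{pro:scheme}(b), it follows that $d_{\mM_n}=c_{x,\iota_0}d_\cK+o_p(r)$ uniformly on $\cK=\cK(\mM_n)$. With~\eqref{eq:source} and Lemma~\ref{le:mapcore} we obtain
\begin{equation}\label{eq:mixture}
\Xi(\mK_{N_n})\convd\Xi_\infty .
\end{equation}
The next step is the Wiener argument of Stufler~\cite[Sec.~6]{St26}.

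\begin{lemma}\label{le:wiener}
Let $F$ be bounded and continuous, and put $u_m=\Exb{F(\Xi(\mK_m))}-\Exb{F(\Xi_\infty)}$, with $u_m=0$ for $m<8$. For every $q\in L^1(\mathbb R)$,
\[
\int q(t)\,u_{k+\lfloor tk^{2/3}\rfloor}\,\mathrm dt\to0,\qquad k\to\infty .
\]
In particular, $k^{-1}\sum_{k\le m\le2k}u_m\to0$.
\end{lemma}

\begin{proof}
Since $(u_m)$ is bounded, the functions $q$ with this property form a closed subspace of $L^1(\mathbb R)$. For $s\in\mathbb R$, apply~\eqref{eq:mixture} with $n=\lfloor(k+sk^{2/3})/\beta\rfloor$. This shows that the subspace contains $t\mapsto\phi(\beta^{2/3}(s-t)/\sigma)$. The Fourier transform of $\phi$ has no zeros, so these translates span a dense subspace by Wiener's theorem~\cite{Wi}. For the last claim, take $q=\mathbf 1_{[0,1]}$ and tile $[k,2k]$ by the corresponding intervals.
\end{proof}

\subsection{Grafting}

Let $K'$ and $K''$ be rooted $3$-connected maps. Let $p_2$ be the root vertex of $K'$, and let $p_1,p_3$ be its neighbours along the root face. Define $q_1,q_2,q_3$ in $K''$ likewise, in the opposite direction. Draw $K''$, with its root face as the outer face, in the root face of $K'$. Add the three edges $p_iq_i$. The resulting unrooted map $K'\#K''$ is $3$-connected: removing two vertices leaves both parts connected and spares one of the new edges.

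Fix $\epsilon>0$ and put $I=[\epsilon m^{2/3},2\epsilon m^{2/3}]\cap\mathbb Z$. Draw a pair $(\mK',\mK'')$ with probability proportional to $w(K')w(K'')$, subject to $\ed(K'')\in I$ and $\ed(K')+\ed(K'')+3=m$.

\begin{lemma}\label{le:graft}
As unrooted maps, $\mK_m$ and $\mK'\#\mK''$ have total variation distance at most $C\epsilon^{3/4}+o(1)$, where $C$ does not depend on $\epsilon$.
\end{lemma}

\begin{proof}
A \emph{bud} of a map $K$ with $m$ edges is a vertex set $U$, together with the middle edge $p_2q_2$, that exhibits $K$ as $K'\#K''$ with $K''=K[U]$ and $\ed(K'')\in I$. Let $Y$ be the number of buds of $\mK_m$. The law of $\mK'\#\mK''$ is that of $\mK_m$ biased by $Y$. So the total variation distance is at most $\sqrt{\operatorname{Var}Y}/\Exb Y$.

Put $\Sigma=\sum_{k\in I}w_k$. Unrooted maps with $m$ edges have total weight $w_m/(2m)$. By~\eqref{eq:wm},
\[
\Exb Y=\frac{2m}{w_m}\,y_x^3\sum_{k\in I}w_{m-3-k}w_k\sim2my_x^3\Sigma\to c\epsilon^{-3/2}.
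\]
It remains to show that $\Exb{Y^2}\le\Exb Y^2+C\Exb Y+o(1)$. Consider an ordered pair of buds with vertex sets $U_1,U_2$. Exactly three edges leave $U_2$, and both $K[U_1]$ and $K-U_1$ are $3$-edge-connected. So $U_2$ cannot split both of them. As both sets are small, they are equal, nested or disjoint. In the disjoint case no edge joins them.

\emph{Equal sets} contribute at most $3\Exb Y$.

\emph{Nested sets.} If $U_2\subsetneq U_1$, then the three edges leaving $U_2$ lie in $K[U_1]$. Contracting $U_2$ to a vertex turns $K[U_1]$ into a $3$-connected map with two roots. This map, $K-U_1$ and $K[U_2]$ determine the configuration. Since $\sum_jjw_j<\infty$, the contribution is at most $C\Exb Y$.

\emph{Disjoint sets with $K_0:=K-U_1-U_2$ $3$-connected.} The configuration is determined by the rooted maps $K_0$, $K[U_1]$, $K[U_2]$, and by the corner of $K-U_2$ at which $U_2$ is attached. There are at most $2m$ such corners. So the contribution is at most $(1+o(1))(2my_x^3\Sigma)^2=\Exb Y^2+o(1)$.

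\emph{Disjoint sets with $K_0$ not $3$-connected.} Let $S$ be a minimal separating set of $K_0$ with at most two vertices. Since $K-U_2-S$ is connected, the attachment path $p_1p_2p_3$ of $U_1$ meets two components of $K_0-S$. Hence $p_2\in S$. The same holds for the middle attachment vertex of $U_2$. So these two vertices lie on a common face of $K_0$.

Let $K_1$ be the rooted $3$-connected map obtained from $K-U_2$ by contracting $U_1$. Given $K_1$, there are at most $\Delta(K_1)^3$ choices for the corner at which $U_2$ is attached. By Lemma~\ref{le:degree}, the contribution is $O(m\Sigma^2\log^3m)=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te:main1}]
Let $k=\ed(\mK'')$. Its law on $I$ is asymptotically proportional to $k^{-5/2}$. Given $k$, the maps $\mK'$ and $\mK''$ are distributed like $\mK_{m-3-k}$ and $\mK_k$. The first part of Lemma~\ref{le:wiener} gives $\Xi(\mK')\convd\Xi_\infty$. The second part shows that $\mK''$ has diameter $O_p(m^{1/6})$.

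Put independent lengths on the edges of $\mK'\#\mK''$. Their maximum is $O_p(\log m)$. A path between vertices of $\mK'$ can avoid $\mK''$ by using at most two edges of the path $p_1p_2p_3$. So grafting changes both distances on $\mK'$ by $O_p(\log m)$. In both metrics, the new vertices are within $o_p(m^{1/4})$ of $\mK'$, and they carry mass $o(1)$ for both measures. Hence $\Xi(\mK'\#\mK'')\convd\Xi_\infty$. Apply Lemma~\ref{le:graft} and let $\epsilon\to0$.
\end{proof}

\section{Scaling limits of planar graphs and non-separable maps}

\subsection{From the core to the whole graph}

The \emph{radius} of a piece is the largest distance from one of its vertices to its set of poles, or to its root.

\begin{proposition}\label{pro:lift}
Suppose that $\mG_n$ follows a core scheme whose pieces have radius larger than $n^{1/5}$ with probability $o(1/n)$. Then $(\mG_n,cn^{-1/4}d_{\mG_n})$ converges to the Brownian sphere in the Gromov--Hausdorff--Prokhorov sense, for some $c>0$. The measure is $\nu_{\mG_n}$ if size counts vertices. It is $\mu_{\mG_n}$ if size counts edges and vertex pieces are single vertices.
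\end{proposition}

\begin{proof}
Write $\cK=\cK(\mG_n)$. By Proposition~\ref{pro:scheme}(a) and Theorem~\ref{te:main1}, the rescaled core converges to the Brownian sphere, and $\mu_\cK\approx\nu_\cK$. By Proposition~\ref{pro:scheme}(b) and Theorem~\ref{te:main1}, we have $d_{\mG_n}=c_{x,\iota_0}d_\cK+o_p(r)$ uniformly on $\cK$. By Proposition~\ref{pro:scheme}(c), all pieces have diameter $o_p(r)$ and size $o_p(n)$. Move the mass of each piece to its poles or root. By Proposition~\ref{pro:scheme}(d) and Lemma~\ref{le:exch}, the result is close to a convex combination of $\mu_\cK$ and $\nu_\cK$.
\end{proof}

To verify the hypothesis, we use the following result of~\cite[Thms.~1.1 and~3.7]{CFGN}. For each small $\epsilon>0$, the diameters of $\mP_k^{(1)}$ and $\mV_k^x$ exceed $k^{1/4+\epsilon}$ with probability at most $\exp(-k^{c\epsilon})$ for large $k$. Suppose that, up to a constant factor, the same bound holds for the probability that a piece has size $k$ and radius larger than $2k^{1/4+\epsilon}$. For $\epsilon<1/28$, its radius then exceeds $n^{1/5}$ with probability at most
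\begin{equation}\label{eq:radius}
\Prb{\text{size}>n^{7/10}}+C\sum_{k\ge n^{1/5}}\exp(-k^{c\epsilon})=O(n^{-21/20}).
\end{equation}

\subsection{Non-separable maps}

\begin{proof}[Proof of Corollary~\ref{co:nonsep}]
Size counts edges, edge pieces are networks, and vertex pieces are single vertices. By the formula of Brown and Tutte~\cite{BT}, non-separable maps with $n$ edges have total weight asymptotic to $cn^{-5/2}z^{-n}$, for some $z=z(x)$. Give a network weight $x$ per non-pole vertex and $z$ per edge. Then (C1) holds, and $\Prb{\xi=k}\sim ck^{-5/2}$ gives (C2).

Adding an edge between the poles gives $\Prb{\iota_0=1,\xi=k}\ge z\Prb{\xi=k-1}$. The chord argument of Lemma~\ref{le:tame} preserves non-separability, so $\iota_0$ is admissible. This proves (C3).

By~\cite{St23}, w.h.p.\ $\mV_n^x$ arises by substituting networks for the edges of a map that has at least $cn$ edges and is a subdivision of a $3$-connected map. The pole distances of that $3$-connected component sum to at least $cn$. By (C1), \eqref{eq:finite} and Chernoff's bound, for small $\delta$ it is exponentially unlikely that a component with fewer than $\delta n$ edges has this property. This proves (C4).

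The radius of a network with $k$ edges is at most the diameter of the corresponding non-separable map with $k+1$ edges. So~\eqref{eq:radius} and Proposition~\ref{pro:lift} apply.
\end{proof}

\subsection{Connected and $2$-connected planar graphs}

A \emph{graph network} is a simple graph with two poles and labelled non-pole vertices that is a single edge, or is planar and $2$-connected once the poles are made adjacent. Let $\mathcal D(z)$ and $\mathcal C^\bullet(z)$ be the exponential generating series of graph networks and of vertex-rooted connected planar graphs. Let $\rho_2$ and $\rho_1$ be their radii of convergence. We use the following known facts.
\begin{itemize}
\item For $k=1,2$, the number of $k$-connected planar graphs on $n$ labelled vertices is asymptotic to $c\,n^{-7/2}\rho_k^{-n}n!$, and $\mathcal C^\bullet(\rho_1)=\rho_2$. At its radius of convergence $\rho$, each of $\mathcal D$ and $\mathcal C^\bullet$ has an expansion
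\[
c_0-c_1(1-z/\rho)+(c_2+o(1))(1-z/\rho)^{3/2}
\]
with positive constants. See~\cite{BGW,GN}.
\item With high probability, $\mP_n^{(1)}$ and $\mP_n^{(2)}$ have a $3$-connected component of linear size. See~\cite[Thm.~6.1]{GNR} and~\cite{FP}, respectively.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{te:main2} for $k=1,2$]
Put $x=\rho_2$. For $k=2$, the edge piece is a graph network, where a network with $j$ non-pole vertices has probability $x^j/(j!\,\mathcal D(x))$. Vertex pieces are single vertices.

For $k=1$, the vertex piece is a rooted connected planar graph, where a graph with $j$ vertices has probability $\rho_1^j/(j!\,x)$. The edge piece is the network above with independent vertex pieces at its non-pole vertices.

By Whitney's theorem, a labelled $3$-connected planar graph $K$ has $4\ed(K)$ rooted embeddings. This gives (C1) with $y=\mathcal D(x)$. The expansions above are preserved by composition, so they give (C2) by~\cite[Thm.~8.1.6]{BGT}. Condition (C4) is the second fact.

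For (C3), consider a graph network with poles $s,t$ at distance larger than $j\ge1$. Embed it together with the edge $st$. The boundary of a face along this edge contains a vertex at distance $j-1$ from $t$ in the network. Join $s$ to this vertex. We obtain a graph network of the same size with pole distance $j$. The new edge is the first edge of every geodesic from $s$ to $t$, so the operation is injective. Thus $\Prb{\iota_0=j}\ge\Prb{\iota_0>j}$, even conditionally on $\xi$. Both parts of (C3) follow.

It remains to bound the radii. For $k=1$, a vertex piece of size $j$ is a rooted copy of $\mP_j^{(1)}$. An edge piece of size $j$ becomes a connected planar graph on $j+2$ vertices when its poles are made adjacent. Each such graph arises with probability at most $C\rho_1^j/j!$, which is at most a constant times its probability under the law of $\mP_{j+2}^{(1)}$. So~\eqref{eq:radius} holds for $k=1$. It then holds for $k=2$, since removing the vertex pieces does not increase the radius. Now apply Proposition~\ref{pro:lift}.
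\end{proof}

\subsection{Three-connected planar graphs}

\begin{proof}[Proof of Theorem~\ref{te:main2} for $k=3$]
The function $x\mapsto y_x$ is continuous and takes all positive values, so we may choose $x$ with $y_x=1$. By Whitney's theorem, $\mP_n^{(3)}$ is, up to labels, the graph of a rooted $3$-connected map with $n$ vertices drawn with probability proportional to $w(K)/(2\ed(K))$.

By the formula of Bender and Wormald, the rooted maps with $n$ vertices have total weight $w'_n\sim cn^{-5/2}$. They have between $3n/2$ and $3n$ edges. So the tail bounds of~\eqref{eq:wm} and Lemma~\ref{le:degree} remain valid for them up to polynomial factors. In particular, $\alpha\ed(K)=n+O(n^{3/5})$ except with superpolynomially small probability.

The proof of Lemma~\ref{le:graft} now applies with sizes counted in vertices, with $w'$ in place of $w$ and $2n/\alpha$ in place of $2m$. It shows that $\mP_n^{(3)}$ is within total variation distance $C\epsilon^{3/4}+o(1)$ of a map $\mK'\#\mK''$. Here $\mK'$ has law proportional to
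\[
w(K')\,w'_{n-\ve(K')}\,\mathbf 1\{\epsilon n^{2/3}\le n-\ve(K')\le2\epsilon n^{2/3}\}.
\]
Since $n^{3/5}=o(n^{2/3})$, replacing $\ve(K')$ by $\lfloor\alpha\ed(K')\rfloor$ in the last two factors changes this law by $o(1)$. The result is a mixture of the maps $\mK_m$ to which the first part of Lemma~\ref{le:wiener} applies. Thus $\Xi(\mK')\convd\Xi_\infty$.

In the same way, $\mK''$ is close to a mixture of the $\mK_m$ over $m\asymp n^{2/3}$, with probabilities $O(n^{-2/3})$. By Theorem~\ref{te:main1}, its diameter is $O_p(n^{1/6})$. We conclude as in the proof of that theorem, by letting $\epsilon\to0$.
\end{proof}

\end{document}
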